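\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Mat}{\mathrm{Mat}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Generic finiteness of the joint spectral radius]{The finiteness property of the joint spectral radius is generic in unbounded dimension}
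\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for an open and dense set of $k$-tuples of compact operators on an infinite-dimensional real or complex Hilbert space, the joint spectral radius is attained by a finite product. In particular, any finite set of matrices can be given the finiteness property, in a stable way, by bordering it with zeros and making an arbitrarily small perturbation. The proof rests on a noncommutative analogue of a theorem of G. Contreras, for H\"older matrix cocycles over subshifts of finite type. MSC primary 15A18, 37H15, 47A13, secondary 37B10.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sA=(A_1,\ldots,A_k)$ be a tuple of bounded operators on a Hilbert space over $\KK=\mathbb{R}$ or $\mathbb{C}$. For a word $u=u_1\cdots u_n$ in the letters $1,\ldots,k$ put $|u|=n$ and $A_u=A_{u_n}\cdots A_{u_1}$. The joint spectral radius of G.-C. Rota and G. Strang \cite{RS} is
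\[\varrho(\sA):=\lim_{n\to\infty}\max_{|u|=n}\|A_u\|^{1/n}.\]
It was shown by M. A. Berger and Y. Wang for matrices \cite{BW}, and by V. S. Shulman and Yu. V. Turovskii for compact operators \cite{ST}, that
\begin{equation}\label{BWF}\varrho(\sA)=\sup_u\rho(A_u)^{1/|u|},\end{equation}
where $\rho$ is the ordinary spectral radius. For matrices, I. D. Morris \cite{M10} proved that restricting the supremum to $|u|\le n$ causes an error which is $O(n^{-r})$ for every $r$.

The best possible behaviour is that this error is eventually zero. One then says that $\sA$ has the \emph{finiteness property}; methods for the exact computation of $\varrho$, such as that of \cite{GP}, depend on it. J. Lagarias and Y. Wang \cite{LW} conjectured that every tuple of matrices has the property. This is false \cite{BM,BTV,HMST}, but counterexamples are believed to be exceptional, and M. Maesumi \cite{Mae} conjectured that they have Lebesgue measure zero. The published evidence consists mainly of computations and of special families of $2\times2$ matrices \cite{JP,MS}.

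In this article we prove the topological form of this conjecture when the dimension is not bounded in advance. Say that $\sA$ has the \emph{stable finiteness property} if there is a word $w$ such that $\varrho(\sB)=\rho(B_w)^{1/|w|}$ for all tuples $\sB$ in a neighbourhood of $\sA$. Distances between tuples are measured in the operator norm.

\begin{theorem}\label{main}
Let $\cH$ be a separable infinite-dimensional real or complex Hilbert space and let $k\ge1$. In the space of $k$-tuples of compact operators on $\cH$, the tuples with the stable finiteness property form an open and dense set.
\end{theorem}

\begin{corollary}\label{matrices}
For every $k\ge1$ and $\varepsilon>0$ there is $D_0$ with the following property. If $D\ge D_0$, then every $k$-tuple of $D\times D$ matrices of Hilbert--Schmidt norm at most $1$ lies within $\varepsilon$ of a $k$-tuple of $D\times D$ matrices with the stable finiteness property.
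\end{corollary}

After rescaling, the corollary applies to $(A_1\oplus0,\ldots,A_k\oplus0)$ for arbitrary matrices $A_i$. The number of matrices is not changed by the perturbation, but the size of the zero block depends on $\varepsilon$. We do not settle Maesumi's conjecture, or its topological form, in a fixed dimension.

The closest earlier results concern Birkhoff averages. G. Contreras \cite{C} proved that a generic Lipschitz function over an expanding map has a periodic maximising measure. Probabilistic versions are due to J. Bochi and Y. Zhang \cite{BZ}, to R. Gao, W. Shen and R. Zhang \cite{GSZ}, and to Z. Hao, I. Koval and Z. Li \cite{HKL}. The typical behaviour of Lyapunov maximising measures is raised as a problem by Bochi in \cite[\S3]{Bo}, and Bochi and E. Garibaldi \cite{BGa} extended the structure theory and the error estimate of \cite{M10} to strongly fibre-bunched cocycles.

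That structure theory reduces the problem locally to the maximisation of a Birkhoff average, but Contreras' theorem does not apply to the resulting function. Its dependence on a letter $n$ steps in the past is of order $\lambda^n$, where $\lambda$ measures a gap between singular values and may be close to $1$. A perturbation of size $\varepsilon$ acting in new coordinates can remember a letter for $n$ steps only with weight about $\varepsilon^n$. Thus the available perturbations are far more regular than the function being perturbed, and they are too weak to close up an orbit directly.

We argue instead by contradiction, using a random perturbation. Its scalar part forces the frequencies of words in an aperiodic extremal set to be rigid. We show that this rigidity implies linear recurrence along a sequence of scales, and produces a long word whose left and right extensions are linked in a cycle. Extremality forces a cross-ratio attached to that cycle to be extremely small. On the other hand, two short words placed at the ends of the long word can be used to send a signal along it through the subdominant directions of the matrices themselves. This moves the cross-ratio by much more than its permitted size.

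Random perturbations by functions of finitely many letters come from \cite{BZ}. The use of the closing lemma of X. Bressaud and A. Quas \cite{BQ} to obtain zero entropy goes back to \cite{M08}. Comparison of word frequencies and reduction to subshifts of small entropy also appear in \cite{HKL}, and our use of convexity in a parameter is in the spirit of \cite{GSZ}. Cross-ratios were applied to extremal products of $2\times2$ matrices by Bochi and M. Rams \cite{BR}.

\section{Linear cocycles}\label{cocycles}

Let $\Sigma\subseteq\{1,\ldots,k\}^{\mathbb{Z}}$ be a nonempty subshift of finite type, defined by forbidding some words of length two, and let $T$ be the left shift. A \emph{word of} a subshift is a word which occurs in one of its points. We write $[w]$ for the set of $x\in\Sigma$ with $x_{1-|w|}\cdots x_0=w$. Fix $\theta\in(0,1)$. For a function $F$ on $\Sigma$ let $\var_nF$ be the supremum of $\|F(x)-F(y)\|$ over pairs with $x_j=y_j$ for $-n<j\le0$, and put
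\[\|F\|_\theta:=\sup\|F\|+\sup_{n\ge1}\theta^{-n}\var_nF.\]
If this is finite then $F(x)$ depends only on the past $x_{\le0}$, and we shall freely evaluate $F$ on left-infinite sequences.

Let $\cC_\theta$ be the space of functions $\cA\colon\Sigma\to GL_d(\KK)$ with $\|\cA\|_\theta<\infty$, and let $\cC^0_\theta$ be the closure in $\cC_\theta$ of the locally constant functions. Write $\cA^n(x)=\cA(T^nx)\cdots\cA(Tx)$. (Transposition and reversal of time identify $\cC_\theta$ with the usual space of H\"older cocycles over a one-sided shift.) For $1\le j\le d$ and a $T$-invariant probability measure $\nu$ put
\[\chi_j(\cA,\nu)=\lim_{n\to\infty}\frac1n\int\log\|{\wedge^j}\cA^n\|\,d\nu,\qquad\beta_j(\cA)=\lim_{n\to\infty}\frac1n\log\sup\|{\wedge^j}\cA^n\|.\]
Then $\beta_j(\cA)=\max_\nu\chi_j(\cA,\nu)$, see \cite[\S3]{M10}. A measure attaining the maximum is called \emph{$\chi_j$-maximising}, and we use the same term for a periodic orbit which carries such a measure. The \emph{index} $\ind\cA$ is the largest $p$ for which $\beta_p(\cA)=p\beta_1(\cA)$. Since $\chi_p\le p\chi_1$, for this $p$ every $\chi_p$-maximising measure is $\chi_1$-maximising.

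\begin{theorem}\label{generic}
For every $d\ge1$ and $\theta\in(0,1)$ there is an open and dense subset of $\cC_\theta$ on which the $\chi_1$-maximising measure is unique, is supported on a periodic orbit, and is a locally constant function of the cocycle. The same holds in $\cC^0_\theta$.
\end{theorem}

No bunching, irreducibility or domination is assumed. We deduce Theorem \ref{generic} from an almost sure statement. Fix $\cA_0\in\cC_\theta$ and a basis $\mathcal{E}$ of $\Mat_d(\KK)$ over $\mathbb{R}$ consisting of matrices of norm one. For each word $w$ of $\Sigma$ and each $e\in\mathcal{E}$ take independent random variables $\varphi_w,\xi_{w,e},\xi'_{w,e}$, uniformly distributed on $[-1,1]$. Put $\alpha_n=\varepsilon_0\theta^n/n$ and
\[\varphi=\sum_w\alpha_{|w|}\varphi_w1_{[w]},\qquad\xi=\sum_{w,e}\alpha_{|w|}\xi_{w,e}1_{[w]}e,\qquad\xi'=\sum_{w,e}\alpha_{|w|}\xi'_{w,e}1_{[w]}e,\]
where $\varepsilon_0>0$ is small enough that always $\|\xi\|,\|\xi'\|\le1/2$. Define
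\begin{equation}\label{random}\cA=e^\varphi(I+\xi)(I+\xi')\cA_0.\end{equation}
Then $\|\cA-\cA_0\|_\theta=O(\varepsilon_0)$, and $\cA\in\cC^0_\theta$ whenever $\cA_0\in\cC^0_\theta$.

\begin{theorem}\label{as}
Almost surely the cocycle \eqref{random} has a $\chi_p$-maximising periodic orbit, where $p=\ind\cA$.
\end{theorem}

Sections \ref{bounded} and \ref{dominated} contain results which hold for all cocycles. Section \ref{words} is concerned with the combinatorics of the extremal set of the random cocycle. Theorems \ref{as}, \ref{generic} and \ref{main} are proved in sections \ref{proofas}, \ref{proofgeneric} and \ref{proofmain}, and section \ref{discussion} discusses extensions. The letters $C$ and $c$ denote positive constants which may change from line to line. They never depend on points, on lengths of words, or on the scale $N$ used below.

\section{Product boundedness and stable periodic orbits}\label{bounded}

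We begin by showing that a gap between the first two growth rates implies product boundedness. For related results on sets of matrices see \cite{M13}.

\begin{lemma}\label{pb}
Let $\cB\in\cC_\theta$ satisfy $\beta_1(\cB)=0$ and $\|{\wedge^2}\cB^n(x)\|\le Ce^{-cn}$ for all $x$ and $n$. Then $\sup_{x,n}\|\cB^n(x)\|<\infty$.
\end{lemma}
\begin{proof}
Let $v$ and $v'$ be unit vectors and put $r_l=\|\cB^l(x)v\|$. Write $\cB^l(x)v'=b_l\cB^l(x)v+v'_l$ with $v'_l\perp\cB^l(x)v$. Then $|b_0|\le1$, $\|v'_l\|\le Ce^{-cl}/r_l$ and $|b_{l+1}-b_l|\le C\|v'_l\|/r_{l+1}$. Summing,
\begin{equation}\label{onevector}\|\cB^m(x)\|\le Cr_m\Big(\min_{0\le l\le m}r_l\Big)^{-2}.\end{equation}
Fix $\eta>0$ with $\theta e^{3\eta}<1$, so that $\|\cB^n\|\le Ce^{\eta n}$, and put $a=\log\sup\|\cB\|\ge0$.

Suppose that the products are unbounded, and fix a large integer $N$. Choose $x,v,n$ with $r_n$ very large. For each $i\ge1$ with $i(a+1)\le\log r_n$, let $t_i$ be the least $t$ such that $\log r_l\ge i(a+1)$ for all $t\le l\le n$. Then $\log r_{t_i}<i(a+1)+a$. By the pigeonhole principle there are two such times $t<t+m$ at which the last $N+1$ letters of $x$ agree and the normalised vectors $\cB^l(x)v/r_l$ are within $1/N$ of each other. Moving the origin to $t$ and renormalising, we may assume that
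\[r_l\ge e^{-a}\quad(0\le l\le m),\qquad r_m\ge e,\qquad\|\cB^m(x)v/r_m-v\|\le1/N,\]
and that some $y\in\Sigma$ of period $m$ satisfies $y_j=x_j$ for $-N\le j\le m$.

Apply \eqref{onevector} at $T^jx$ to the vector $\cB^j(x)v/r_j$. As $e^{-a}\le r_j\le Ce^{\eta j}$, this gives $\|\cB^{m-j}(T^jx)\|\le Ce^{2\eta j}r_m$. Therefore
\[\|\cB^m(x)-\cB^m(y)\|\le\sum_{j=1}^m\|\cB^{m-j}(T^jx)\|\cdot C\theta^{N+j}\cdot\|\cB^{j-1}(y)\|\le C\theta^Nr_m.\]
The matrix $\cB^m(y)/r_m$ is thus bounded independently of $N$, and it moves $v$ by at most $C\theta^N+1/N$. For large $N$ its spectral radius exceeds $1/2$. Then $\rho(\cB^m(y))>1$, contradicting $\beta_1(\cB)=0$.
\end{proof}

We write $\sigma_1\ge\cdots\ge\sigma_d$ for singular values. The theorem of Bochi and N. Gourmelon \cite{BGo} states that a continuous invertible cocycle over a compact invertible system has a dominated splitting $E\oplus F$ with $\dim E=p$ if and only if the ratio $\sigma_{p+1}/\sigma_p$ of its products decays uniformly and exponentially. (The complex case follows from the real one.) In that case $E(x)$ is the limit of the spans of the first $p$ left singular vectors of $\cA^n(T^{-n}x)$, so in our setting it is a continuous function of the past. We regard the case $p=d$ as trivially dominated.

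\begin{lemma}\label{mather}
Let $\cA\in\cC_\theta$, $p=\ind\cA$ and $\cB=e^{-\beta_p(\cA)}{\wedge^p}\cA$.
\begin{enumerate}
\item[(a)] The products $\cB^n$ are uniformly bounded, and $\|{\wedge^2}\cB^n\|\le Ce^{-cn}$.
\item[(b)] There is a minimal subshift $Z\subseteq\Sigma$ over which $\cA$ has a dominated splitting with $\dim E=p$, and on which every invariant measure is $\chi_p$-maximising.
\item[(c)] All cocycles close to $\cA$ have index at most $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $p<d$ we have $\|{\wedge^2}({\wedge^p}M)\|=\|{\wedge^{p-1}}M\|\,\|{\wedge^{p+1}}M\|$ and $\beta_{p-1}+\beta_{p+1}<2\beta_p$, with the convention $\beta_0=0$. For $p=d$ we have ${\wedge^2}\cB=0$. So (a) follows from Lemma \ref{pb}.

The norms $|v|_x=\sup_{n\ge0}\|\cB^n(x)v\|$ are uniformly equivalent to the Euclidean norm and are not expanded by $\cB$. Let $\mu$ be $\chi_p$-maximising. The logarithms of the operator norms of $\cB^n$ with respect to these norms form a nonpositive subadditive sequence with $\mu$-average growth rate zero, so they vanish almost everywhere. Hence $\|\cB^n(x)\|\ge c$ for all $n$ and all $x$ in the support of $\mu$. On the support, the ratio $\sigma_{p+1}/\sigma_p$ for $\cA^n$ equals $\|{\wedge^2}\cB^n\|/\|\cB^n\|^2$ and decays exponentially. Any minimal subset of the support satisfies (b).

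Domination persists under perturbation, so $\chi_p(\cdot,\mu)$ is continuous at $\cA$. Since $\beta_1\ge\chi_p(\cdot,\mu)/p$ with equality at $\cA$, the function $\beta_1$ is lower semi-continuous at $\cA$. Each $\beta_j$ is upper semi-continuous, and (c) follows.
\end{proof}

For a periodic orbit $O$ of least period $q$, let $\psi_O(x)=0$ if $x_{-q}\cdots x_0$ is a word of $O$, and $\psi_O(x)=1$ otherwise. The next lemma is a variant of known stability criteria, compare \cite{M10b}. It is stated for operators since it will be used twice.

\begin{lemma}\label{lock}
Let $\cB$ be a function from $\Sigma$ to the bounded operators on a Hilbert space, with $\|\cB\|_\theta<\infty$. Suppose that for some periodic orbit $O$ of least period $q$ and some $\eta>0$,
\[\|\cB^n(x)\|\le C\exp\Big(-\eta\sum_{j=1}^n\psi_O(T^jx)\Big)\qquad\text{for all }x,n.\]
Let $o\in O$, and suppose that the spectrum of $\cB^q(o)$ consists of an algebraically simple eigenvalue of modulus $1$ and a set contained in a smaller disc. If $\|\widetilde\cB-\cB\|_\theta$ is small enough, then $\lim_n\sup_x\|\widetilde\cB^n(x)\|^{1/n}=\rho(\widetilde\cB^q(o))^{1/q}$.
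\end{lemma}
\begin{proof}
Multiplying $\widetilde\cB$ by a scalar close to $1$, we may assume that $\widetilde\cB^q(o)$ and $\cB^q(o)$ have the same leading eigenvalue. It suffices to show that the products of $\widetilde\cB$ are bounded. Below, $o(1)$ refers to the limit $\widetilde\cB\to\cB$. The norms
\[|v|_x=\sup_{n\ge0}\exp\Big(\eta\sum_{j=1}^n\psi_O(T^jx)\Big)\|\cB^n(x)v\|\]
are uniformly equivalent to the original norm. As a map from $|\cdot|_x$ to $|\cdot|_{Tx}$, the operator $\cB(Tx)$ has norm at most $e^{-\eta\psi_O(Tx)}$, and $\widetilde\cB(Tx)$ has norm at most $e^{-\eta\psi_O(Tx)}+o(1)$.

Call $(x,n)$ a \emph{run} if $\psi_O(T^jx)=0$ for $1\le j\le n$. Then $x$ agrees at the positions $0,\ldots,n$ with a point $o'\in O$. By the spectral hypothesis, $\widetilde\cB^n(o')\to\cB^n(o')$ uniformly in $n$. Moreover
\[\widetilde\cB^n(x)-\widetilde\cB^n(o')=\sum_{j=1}^n\widetilde\cB^{n-j}(T^jo')\big(\widetilde\cB(T^jx)-\widetilde\cB(T^jo')\big)\widetilde\cB^{j-1}(x).\]
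The $j$th term is bounded by $C\theta^j(1+o(1))^j$, and it converges uniformly to the corresponding term for $\cB$. So $\widetilde\cB^n(x)\to\cB^n(x)$ uniformly over all runs. For $\widetilde\cB$ close to $\cB$, therefore, the product along any run has norm at most $e^{\eta/2}$ in the new norms, while any step with $\psi_O=1$ has norm at most $e^{-\eta/2}$. Every product is made up of such steps separated by runs, so it has norm at most $e^{\eta/2}$.
\end{proof}

\section{Estimates near a dominated set}\label{dominated}

Fix $\cA$, $p$ and $Z$ as in Lemma \ref{mather}. Let $\cW_m$ be the set of words of $Z$ of length $m$. The \emph{Rauzy graph} $G_m$ has vertex set $\cW_m$ and edge set $\cW_{m+1}$, each edge leading from its prefix to its suffix. It is strongly connected, because $Z$ is minimal. Let $Z_m\supseteq Z$ be the subshift of finite type formed by the bi-infinite paths in $G_m$.

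Consider invertible complex matrices $M_j$ and $p$-dimensional subspaces $E_j$ of $\mathbb{C}^d$ with $M_jE_{j-1}=E_j$. Let $P_j$ be the orthogonal projection onto $E_j$; the distance between subspaces is the norm of the difference of their projections. Define operators on $\Mat_d(\mathbb{C})$ by
\[\cL_j(X)=(I-P_j)M_jX(M_j|_{E_{j-1}})^{-1}P_j,\]
and put $\omega(i,j)=\|\cL_j\cdots\cL_{i+1}\|$. If $M=M_j\cdots M_{i+1}$, then
\[\omega(i,j)=\|(I-P_j)M\|\cdot\|(M|_{E_i})^{-1}\|.\]
For $x\in Z$ let $\omega_t(x)$ be the value of $\omega(0,t)$ for $M_j=\cA(T^jx)$ and $E_j=E(T^jx)$. By submultiplicativity and domination,
\begin{equation}\label{lambda}\lambda:=\lim_{t\to\infty}\Big(\sup_Z\omega_t\Big)^{1/t}=\inf_{t\ge1}\Big(\sup_Z\omega_t\Big)^{1/t}<1.\end{equation}
If $p=d$ then $\lambda=0$.

\begin{lemma}\label{stable}
Let $\max(\lambda,\theta)<\zeta<1$. There is $\delta>0$ such that the following holds for $Y=Z_r$ whenever $r$ is large enough. Call a sequence of complex matrices $(M_j)_{j\le n}$ \emph{admissible along} $y\in Y$ if $\|M_j-\cA(T^jy)\|\le\delta$ for all $j$. Each admissible sequence has subspaces $E_j=M_jE_{j-1}$, where $E_j$ is the limit as $i\to-\infty$ of the span of the first $p$ left singular vectors of $M_j\cdots M_{i+1}$. They depend holomorphically on the sequence, and:
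\begin{enumerate}
\item[(a)] $\omega(i,j)\le C\zeta^{j-i}$ for all $i<j$;
\item[(b)] if $(M_j)$ and $(M_j')$ are admissible along $y$ and $y'$, and $y_i=y'_i$ for $m<i\le j$, then
\[d(E_j,E'_j)\le C\zeta^{j-m}+C\sum_{m<i\le j}\zeta^{j-i}\|M_i-M_i'\|.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $q$ with $\sup_Z\omega_q<\zeta^q/2$. Represent subspaces near $E(x)$ as graphs of linear maps $E(x)\to E(x)^\perp$. In these charts, the derivative at $E(x)$ of the map induced by $\cA^q(x)$ has norm $\omega_q(x)$. By compactness there is $\kappa>0$ such that every matrix sufficiently close to $\cA^q(x)$ is $\zeta^q$-Lipschitz on the ball of radius $2\kappa$ about $E(x)$, for every $x\in Z$.

For each word in $\cW_r$ choose $x\in Z$ ending in that word, and put $\widehat E(y)=E(x)$ for all $y\in Y$ ending in it. If $r$ is large and $\delta$ is small, then $M_{j+q}\cdots M_{j+1}$ is $\zeta^q$-Lipschitz on the closed $\kappa$-ball about $\widehat E(T^jy)$ and maps it into the closed $\kappa$-ball about $\widehat E(T^{j+q}y)$. There is therefore exactly one sequence $(E_j)$ in these balls which is invariant under the $q$-fold products. It is a uniform limit of holomorphic functions of the matrices. By increasing $r$ and decreasing $\delta$ we can make $E_j$ as close to $\widehat E(T^jy)$ as we wish, and uniqueness then gives $M_jE_{j-1}=E_j$. The Lipschitz bound gives (a), and iterating it gives (b).

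Finally let $M=M_j\cdots M_{i+1}$. A unit vector in the span of the first $p$ left singular vectors of $M$ has the form $Mv$ with $\|v\|\le\|(M|_{E_i})^{-1}\|$. It is therefore within $\omega(i,j)$ of $E_j$.
\end{proof}

Since $\sigma_{p+1}(M)/\sigma_p(M)\le\omega(i,j)$, every cocycle uniformly $\delta$-close to $\cA$ is dominated over $Y$, and the $E_j$ form its dominating bundle. In particular $E$ and $\omega_t$ are defined on $Y$. As $\theta<\zeta$, part (b) gives $\var_nE\le C\zeta^n$ on $Y$. If $y,y'\in Y$ agree at the positions $-m<j\le t$, then $\|\cL_j-\cL'_j\|\le C\zeta^{m+j}$ for $1\le j\le t$. A telescoping sum and (a) then give
\begin{equation}\label{omegavar}|\omega_t(y)-\omega_t(y')|\le C\zeta^{t+m}.\end{equation}
Let $f(y)$ be the logarithm of the absolute value of the determinant of $\cA(y)\colon E(T^{-1}y)\to E(y)$, taken in orthonormal bases. Then $\var_nf\le C\zeta^n$ on $Y$. The following is the usual Ma\~n\'e lemma.

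\begin{lemma}\label{mane}
There are functions $\Psi$ and $\cD\ge0$ on $Y$, depending only on the past, such that
\[f=\beta_p(\cA)+\Psi\circ T^{-1}-\Psi-\cD,\qquad\var_n\Psi\le C\zeta^n,\]
and such that $\cD(y)\le C\zeta^n$ whenever $y$ ends in a word of $\cW_n$. In particular, for $m\ge r$ every invariant measure $\nu$ on $Z_m$ satisfies
\begin{equation}\label{deficit}\beta_p(\cA)-\chi_p(\cA,\nu)\le C\zeta^m.\end{equation}
\end{lemma}
\begin{proof}
Let $\Psi(y)$ be the supremum of $\sum_{j=1}^n(f(T^jz)-\beta_p)$ over $n\ge0$ and over $z\in Y$ with the same past as $y$. It is finite by Lemma \ref{mather}(a). Points ending in the same $n\ge r$ letters have the same possible futures, so $\var_n\Psi\le C\zeta^n$. The function $\cD$ defined by the displayed equation is nonnegative. Its integral against an invariant measure on $Z$ is zero, so it vanishes on the minimal set $Z$. This gives the bound on $\cD$, and \eqref{deficit} follows because $\chi_p(\cA,\nu)\ge\int f\,d\nu$.
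\end{proof}

\section{Frequencies of words}\label{words}

From now until the end of section \ref{proofas}, $\cA$ is the random cocycle \eqref{random}.

\begin{lemma}\label{convex}
Almost surely the following holds for all sufficiently large $n$. If $1\le p\le d$, $|w|=n$, $\mu$ is $\chi_p$-maximising and $\nu$ is invariant, then
\[(\nu[w]-\mu[w])^2\le4(3k/\theta)^n\big(\beta_p(\cA)-\chi_p(\cA,\nu)\big).\]
\end{lemma}
\begin{proof}
Fix all the variables except $t=\alpha_n\varphi_w$, and regard $b(t)=\beta_p(\cA)/p$ as a function of $t\in\mathbb{R}$. It is convex with slopes in $[0,1]$, so $b''$ is a measure of mass at most $1$. Put $\Lambda=(3k/\theta)^n$. By the Hardy--Littlewood maximal inequality, outside a set of $t$ of Lebesgue measure at most $C/\Lambda$ we have
\[b(t+\tau)+b(t-\tau)-2b(t)\le\Lambda\tau^2\qquad\text{for all }\tau\in\mathbb{R}.\]
The exceptional event has probability at most $Cn(3k)^{-n}$, which is summable over all $w$ and $p$. So almost surely it occurs only finitely often.

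Put $\Delta=(\beta_p(\cA)-\chi_p(\cA,\nu))/p$. We have $b(t+\tau)\ge b(t)-\Delta+\tau\nu[w]$ and $b(t-\tau)\ge b(t)-\tau\mu[w]$. Hence $\tau(\nu[w]-\mu[w])\le\Delta+\Lambda\tau^2$ for all $\tau$, which gives the result.
\end{proof}

The number of \emph{occurrences} of $w$ in a closed path of $G_m$ is the number of its edges, counted with multiplicity, which end in $w$. We use the theorem of Bressaud and Quas \cite[Theorem 1]{BQ} in the following form: for any subshift, the shortest closed path in $G_m$ has length $e^{o(m)}$.

\begin{lemma}\label{rigid}
Suppose that $\cA$ satisfies the conclusion of Lemma \ref{convex}, and let $Z$ be as in Lemma \ref{mather}. Then $Z$ has zero topological entropy and a unique invariant measure $\mu$. Moreover there is an integer $K\ge2$ such that for all large $m$:
\begin{enumerate}
\item[(F)] every word $w$ with $|w|\le m/K$ occurs exactly $q\mu[w]$ times in every closed path of $G_m$ of length $q$.
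\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu$ be invariant on $Z$, and fix $\zeta$ as in Lemma \ref{stable}. Combine Lemma \ref{convex} with \eqref{deficit}. If $K$ is large enough, then for all large $m$ and all invariant $\nu$ on $Z_m$,
\begin{equation}\label{tv}\sum_{|w|=n}|\nu[w]-\mu[w]|\le\zeta^{m/4}\end{equation}
for $n=\lfloor m/K\rfloor$, and hence for all smaller $n$. Thus $\mu$ is unique. Taking for $\nu$ the measure on the shortest closed path, we see that the distribution of words of length $\lfloor m/K\rfloor$ under $\mu$ gives mass at least $1-\zeta^{m/4}$ to a set of $e^{o(m)}$ words. So $\mu$ has zero entropy, and $|\cW_m|=e^{o(m)}$ by the variational principle.

The frequency of $w$ in a simple closed path of $G_m$ or $G_{m+1}$ is a rational number with denominator at most $|\cW_{m+1}|$. If $|w|\le m/K$, then by \eqref{tv} any two of these numbers differ by at most $2\zeta^{m/4}<|\cW_{m+1}|^{-2}$, so they are equal. Letting $m$ increase, we see that their common value is $\mu[w]$. Every closed path decomposes into simple ones.
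\end{proof}

The next proposition is purely combinatorial.

\begin{proposition}\label{comb}
Let $Z$ be an infinite minimal subshift with an invariant measure $\mu$, and suppose that \emph{(F)} holds for all large $m$.
\begin{enumerate}
\item[(a)] For large $m$, two occurrences of a word of length $m$ in a word of $Z$ start more than $m/K$ positions apart.
\item[(b)] There are an integer $R$ and infinitely many integers $N$, called \emph{good}, such that every word in $\cW_{RN}$ contains every word in $\cW_N$.
\item[(c)] There is $g_0$ with the following property. For every integer $\Gamma\ge2$ there is $\gamma>0$ such that for every large good $N$ one can find integers $g,\ell,L_0$ and $L=\Gamma L_0$ with
\[2\le g\le g_0,\qquad L_0\ge\gamma N,\qquad4KL\le\ell\le N/2,\]
a word $W$ of length $\ell$, and words $u_i,w_i$ \emph{(}$i\in\mathbb{Z}/g\mathbb{Z}$\emph{)} of length $L$, such that all the words $u_iWw_i$ and $u_{i+1}Ww_i$ are words of $Z$. The suffixes of length $L_0$ of the $u_i$ are distinct, and the prefixes of length $L_0$ of the $w_i$ are distinct.
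\end{enumerate}
\end{proposition}
\begin{proof}
(a) Two occurrences at distance $q$ give a closed path of length $q$ in $G_m$. By (F) it contains every word in $\cW_{\lfloor m/K\rfloor}$. Since $Z$ is infinite, there are more than $m/K$ such words.

(b) Let $H_j$ be the entropy of the distribution of words of length $K^j$ under $\mu$. By (a) we have $H_j\ge\log K^{j-1}$ for large $j$. Suppose that $j$ is large and that
\begin{enumerate}
\item[$(*)$] no word of length $K^{j-1}-1$ occurs twice in a word of $Z$ of length $K^{j+2}$.
\end{enumerate}
We claim that $U\in\cW_{K^{j+2}}$ is determined by its prefix $S$ and suffix $S'$ of length $K^j$. Two words with the same $S$ and $S'$ are paths in $G_{K^j}$ with the same length and endpoints. Close both by the same path and apply (F): the two words have the same subwords of length $K^{j-1}$. By $(*)$, these subwords and $S$ determine $U$ letter by letter.

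Let $q$ be the greatest common divisor of the lengths of the closed paths in $G_{K^j}$. By (F), $q\mu[w]$ is a positive integer for each $w\in\cW_{K^{j-1}}$, so $\log q\ge H_{j-1}$. The vertices of $G_{K^j}$ can be labelled by $\mathbb{Z}/q\mathbb{Z}$ so that the label increases by one along each edge. If $U$ is distributed according to $\mu$, then the label of $S$ is uniformly distributed, and it is a function of $S'$ as well as of $S$. Therefore
\[H_{j+2}\le2H_j-\log q\le2H_j-H_{j-1}.\]
The nonnegative increments $I_j=H_j-H_{j-1}$ thus satisfy $I_{j+1}+I_{j+2}\le I_j$. If this held for all large $j$ then $\sum I_j$ would converge, which is false. So $(*)$ fails for infinitely many $j$.

For such $j$ the graph $G_{K^{j-1}-1}$ has a closed path of length at most $K^{j+2}$. Put $N=K^{j-4}$. By (F) this path contains every word in $\cW_{KN}$, so $|\cW_{KN}|\le K^6N$. With $R=K^6+K$, every word in $\cW_{RN}$ repeats a word of length $KN$. It therefore traverses a closed path of $G_{KN}$, and by (F) it contains every word in $\cW_N$.

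(c) Let $N$ be good and large, and put $g_0=20K^2R+1$. By (a), a word of length at least $N/(20K)$ occurs at most $g_0$ times in a given word of $\cW_{RN}$. By (b), it has at most $g_0$ extensions in $Z$ by any prescribed numbers of letters on the left and right, provided that the total length is at most $N$.

As $Z$ is infinite, some $S\in\cW_{\lfloor N/2\rfloor-1}$ can be followed by two different letters $a$ and $a'$. Let $S_t$ be its suffix of length $t$. There are at most $g_0$ values $t\ge N/4$ for which $S_t$ can be preceded by two different letters. Hence there are $N/4\le m<m'\le|S|$ with $m'-m\ge N/(5g_0+5)$ such that $S_{m'}$ is the only word in $\cW_{m'}$ ending in $S_m$. Take simple closed paths of $G_{m'}$ through the edges $S_{m'}a$ and $S_{m'}a'$. The word $S_ma$ occurs in the first and not in the second. Let $\nu$ be the difference of the two corresponding invariant probability measures, and let $V$ be a shortest word with $\nu[V]\ne0$. By (F),
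\[N/(4K)<|V|\le m+1\le N/2.\]

Delete $\lfloor|V|/4\rfloor$ letters from each end of $V$ to obtain $V_0$. Let $e(t)$ be the number of extensions of $V_0$ by $\lfloor|V|/4\rfloor+t$ letters on the left, plus the number of such extensions on the right. For $t\le N/2$ this function is nondecreasing and at most $2g_0$. Put
\[t_0=\Big\lfloor\frac{(3\Gamma)^{-2g_0}N}{100K^2(g_0+1)}\Big\rfloor.\]
One of the numbers $t=(3\Gamma)^jt_0$ with $0\le j<2g_0$ satisfies $e(t)=e(3\Gamma t)$. For this $t$ put $L_0=3t$ and $L=\Gamma L_0$, and obtain $W$ from $V$ by deleting $2t$ letters from each end. Then $W$ contains $V_0$, the required inequalities for $\ell=|W|$ and $L_0$ hold, and
\[\ell+L_0<|V|<\ell+2L_0\le m'+1.\]
Consider the matrix $(\nu[uWw])$ indexed by words $u,w$ of length $L_0$. It is nonzero because $\nu[V]\ne0$. Its row and column sums vanish because $V$ is shortest. Its nonzero entries correspond to words of $Z$, because $\ell+2L_0\le m'+1$. The bipartite graph of nonzero entries has no vertex of degree one, so it contains a simple cycle $u_1,w_1,u_2,\ldots,u_g,w_g$ with $2\le g\le g_0$.

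Since $e(t)=e(3\Gamma t)$, each $u_iW$ has only one extension in $Z$ by $L-L_0$ letters on the left, and each $Ww_i$ has only one such extension on the right. Replacing $u_i$ and $w_i$ by these extensions completes the proof.
\end{proof}

\section{Proof of Theorem \ref{as}}\label{proofas}

\subsection*{The cross-ratio}
Let $Y\subseteq\Sigma$ be a subshift of finite type. For each word $u$ of $Y$ fix a left-infinite sequence of $Y$ ending in $u$. A \emph{datum of size $N$} consists of an integer $1\le p\le d$, coordinate projections $\pi_i\colon\mathbb{C}^d\to\mathbb{C}^p$, and words $W,u_i,w_i$ of $Y$ of length at most $N$, where $i\in\mathbb{Z}/g\mathbb{Z}$, $g\ge2$, $|W|=\ell$ and $|u_i|=|w_i|=L$.

For $(a,b)$ of the form $(i,i)$ or $(i+1,i)$, let $z^{ab}$ be the sequence fixed for $u_a$, followed by $Ww_b$. We place $W$ at the positions $1,\ldots,\ell$, so that $z^{ab}$ ends at $n=\ell+L$. We require that each $z^{ab}$ be a left-infinite sequence of $Y$. Put $M^{ab}_j=\cA(z^{ab}_{\le j})$. If $\cA$ has a dominated splitting over $Y$ with $\dim E=p$, let $B_a$ be a $d\times p$ matrix whose columns span $E(z^{ab}_{\le0})$, and define
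\[\Phi^{ab}=\log\big|\det(\pi_bM^{ab}_n\cdots M^{ab}_1B_a)\big|,\qquad h=\sum_{i\in\mathbb{Z}/g\mathbb{Z}}\big(\Phi^{ii}-\Phi^{i+1,i}\big).\]
Any contribution to $\Phi^{ab}$ which depends only on $a$ cancels from $h$. In particular $h$ does not depend on the choice of the $B_a$. It is a continuous function of the random variables on the open set where $\cA$ is dominated in this way and the determinants are nonzero. On that set it is affine in each $\varphi_w$ and smooth in any finite number of the variables.

\begin{lemma}\label{BC}
Almost surely the following holds for every $Y$, every integer $g_0$, and every rational $\gamma>0$ such that $h_{\mathrm{top}}(Y)<\gamma/(16g_0+24)$. Let $N$ be large enough, take a datum of size $N$ with $g\le g_0$ for which $h$ is defined, and let $U,U'$ be words of $Y$ of length at most $N$.
\begin{enumerate}
\item[(a)] If $\partial h/\partial\varphi_U\ne0$, then $|h|>e^{-\gamma N}|\partial h/\partial\varphi_U|$.
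\item[(b)] Let $e,e'\in\mathcal{E}$ and $\kappa>0$. Suppose that as $(\xi_{U,e},\xi'_{U',e'})$ ranges over $[-1,1]^2$, with the other variables fixed, $h$ remains defined and its mixed second derivative has absolute value at least $\kappa$. Then $|h|>e^{-\gamma N}\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a given choice, (a) fails with probability at most $e^{-\gamma N}$. For (b) we use a standard sublevel estimate, compare \cite{CCW}. Suppose that $|\partial_s\partial_tF|\ge1$ on $[-1,1]^2$, and let $S=\{|F|\le\epsilon\}$. For $t\ne t'$, the set of $s$ with $(s,t),(s,t')\in S$ has measure at most $\min(2,4\epsilon/|t-t'|)\le(8\epsilon/|t-t'|)^{1/2}$. By the Cauchy--Schwarz inequality, $S$ has area at most $C\epsilon^{1/4}$. So (b) fails with probability at most $Ce^{-\gamma N/4}$.

Each choice involves at most $2g_0+3$ words of $Y$, so there are at most $Ce^{\gamma N/8}$ choices. The Borel--Cantelli lemma applies, and there are only countably many triples $(Y,g_0,\gamma)$.
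\end{proof}

Now fix values of the random variables for which Lemmas \ref{convex} and \ref{BC} hold. Let $p=\ind\cA$, and let $Z$ be given by Lemma \ref{mather}. To prove Theorem \ref{as} it is enough to show that $Z$ is finite, so suppose that it is infinite.

Let $K$, $R$ and $g_0$ be given by Lemma \ref{rigid} and Proposition \ref{comb}, and put $\lambda_*=\max(\lambda,\theta)$. Choose an integer $\Gamma$ with
\begin{equation}\label{Gamma}\lambda_*^\Gamma\le e^{-2}\theta^{40K};\end{equation}
in particular $\Gamma\ge40K$. Let $\gamma\in(0,1)$ be a rational number for which Proposition \ref{comb}(c) holds, and put
\[\varepsilon=\tfrac{1}{10}\gamma\min(1,|\log\lambda_*|),\qquad\zeta=\lambda_*e^\varepsilon.\]
Since $h_{\mathrm{top}}(Z_r)\to h_{\mathrm{top}}(Z)=0$, we may take $Y=Z_r$ with $r$ so large that both Lemma \ref{stable} and Lemma \ref{BC} apply.

Let $N$ be a large good integer, and take the words given by Proposition \ref{comb}(c). We shall often use the inequalities
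\begin{equation}\label{small}\zeta^t\le\lambda_*^te^{\varepsilon N}\quad(0\le t\le N),\qquad\lambda_*^{L_0}\le e^{-10\varepsilon N}.\end{equation}
Write $E^{ab}_j=E(z^{ab}_{\le j})$. Choose $\pi_b$ so that the absolute value of its determinant on $E^{bb}_n$ is as large as possible. That value is bounded below by a constant. So the function $\Theta_b(E)=\log|\det(\pi_b|_E)|$ is Lipschitz on a ball of fixed radius about $E^{bb}_n$. This ball contains $E^{b+1,b}_n$, which is within $C\zeta^n$ of its centre. We now have a datum of size $N$ for which $h$ is defined.

\begin{lemma}\label{tie}
We have $|h|\le C\zeta^{\ell+L}$.
\end{lemma}
\begin{proof}
Take the $B_a$ to have orthonormal columns. By Lemma \ref{mane},
\[\Phi^{ab}=n\beta_p+\Psi(z^{ab}_{\le0})-\Psi(z^{ab}_{\le n})-\sum_{j=1}^n\cD(z^{ab}_{\le j})+\Theta_b(E^{ab}_n).\]
The first two terms, and the terms of the sum with $j\le\ell$, depend only on $a$. The terms with $j>\ell$ are at most $C\zeta^{L+j}$, since $u_aWw_b$ is a word of $Z$. The two remaining terms change by at most $C\zeta^n$ when $(b,b)$ is replaced by $(b+1,b)$.
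\end{proof}

We shall contradict Lemma \ref{BC} by finding a large derivative of $h$.

\subsection*{The case $\lambda\le\theta$}
Let $U$ consist of the last $L_0$ letters of $u_1$, then $W$, then the first $L_0$ letters of $w_1$. The derivative $\partial\Phi^{ab}/\partial\varphi_U$ is $p\alpha_{|U|}$ times the number of occurrences of $U$ in $z^{ab}$ which end at a positive position. Those ending at or before $\ell$ depend only on $a$. An occurrence ending after $\ell$ contains a copy of $W$ displaced by at most $L<\ell/K$. By Proposition \ref{comb}(a) the displacement is zero, and then $a=b=1$. Hence $\partial h/\partial\varphi_U=p\alpha_{\ell+2L_0}$. By Lemma \ref{tie}, \eqref{Gamma} and \eqref{small},
\[\frac{|h|}{|\partial h/\partial\varphi_U|}\le CNe^{\varepsilon N}\theta^{L-2L_0}\le CNe^{\varepsilon N-2L_0}<e^{-\gamma N}\]
for large $N$. This contradicts Lemma \ref{BC}(a).

\subsection*{The case $\lambda>\theta$}
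Here $\lambda_*=\lambda$. We first show that at good scales $\omega_t$ is never much smaller than $\lambda^t$. The argument is of a type familiar from the study of uniform cocycles, see \cite{DL}.

\begin{lemma}\label{uniform}
For all large good $N$, all $x\in Z$ and all $t\le3N/4$, we have $\omega_t(x)\ge\lambda^te^{-\varepsilon N}$.
\end{lemma}
\begin{proof}
Suppose that the inequality fails for some $x$ and $t$. Every $y\in Z$ contains the word $x_{t-N+1}\cdots x_t$ within the positions $1,\ldots,RN$. Apply Lemma \ref{stable}(a) and \eqref{omegavar} on $Z$ with $\zeta'=\lambda e^{\varepsilon'}$ in place of $\zeta$, for a small $\varepsilon'>0$. This gives
\[\omega_{RN}(y)\le C\zeta'^{RN-t}\big(\lambda^te^{-\varepsilon N}+C\zeta'^N\big)\le C\lambda^{RN}e^{(R+1)\varepsilon'N}\big(e^{-\varepsilon N}+\lambda^{N/4}\big).\]
If $\varepsilon'$ is small enough and $N$ is large, then $\sup_Z\omega_{RN}<\lambda^{RN}$. This contradicts \eqref{lambda}.
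\end{proof}

Put $J=8KL_0$ and $i_0=2J$, so that $L\ge5J$ and $\ell\ge40J$. Let $j_0$ be the first position at which $z^{11}$ and $z^{1g}$ differ; thus $\ell<j_0\le\ell+L_0$. These two sequences are the only ones with $a=1$, and they enter $h$ with signs $+$ and $-$ respectively. Since $z^{11}$ agrees with a point of $Z$ at the positions $-L<j\le n$, Lemma \ref{uniform}, \eqref{omegavar} and \eqref{small} show that along $z^{11}$
\begin{equation}\label{lower}\omega(i_0,j_0)\ge\lambda^{j_0-i_0}e^{-\varepsilon N}-C\zeta^{j_0+L}\ge\tfrac12\lambda^{\ell-i_0+L_0}e^{-\varepsilon N}.\end{equation}

Let $U$ be the word of length $i_0+L_0$ in $z^{11}$ which ends at $i_0$, and let $U'$ be the word of length $J$ in $z^{11}$ which ends at $j_0$. By Proposition \ref{comb}(a),
\begin{equation}\label{sep}\begin{gathered}\text{two occurrences of a word of length at least $J-1$}\\ \text{in a word of $Z$ are more than $4L_0$ positions apart.}\end{gathered}\end{equation}
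Take $X,X'\in\Mat_d(\KK)$ of norm at most $5$. Replace $\xi$ by $\xi+s1_{[U]}X$ and $\xi'$ by $\xi'+s'1_{[U']}X'$, where $s$ and $s'$ are small complex numbers, and let $h(s,s')$ be the new value of $h$. Along each sequence $z^{ab}$ the matrix $M_j$ is replaced by
\[(I+sX_j)(I+s'X'_j)M_j,\]
where $X_j$ and $X'_j$ are the values at $z^{ab}_{\le j}$ of the $\theta$-H\"older functions
\[1_{[U]}X(I+\xi)^{-1},\qquad1_{[U']}(I+\xi)X'(I+\xi')^{-1}(I+\xi)^{-1}.\]
It is convenient to give a separate parameter to one occurrence of $U$. Define $\tilde h(\sigma,s,s')$ in the same way as $h(s,s')$, except that at the position $i_0$ in $z^{11}$ and $z^{1g}$ we use $\sigma$ in place of $s$. Thus $h(s,s')=\tilde h(s,s,s')$. On a polydisc whose radius does not depend on $N$, all the sequences are admissible and, by Lemma \ref{stable}(b), the determinants do not vanish. So $\tilde h$ is pluriharmonic there.

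\begin{lemma}\label{upper}
On this polydisc, $|\tilde h(\sigma,s,s')|\le C\zeta^{\ell-i_0}$ and $|\tilde h(0,s,s')|\le C\zeta^{\ell-i_0+4L_0}$.
\end{lemma}
\begin{proof}
The word $U$ ends at $i_0$ only if $a=1$. By \eqref{sep}, applied to the first $2J$ letters of $W$, it ends at no other position within $4L_0$ of $i_0$. An occurrence of $U$ ending after $i_0+4L_0$, or of $U'$ ending at or after $J$, involves only positive positions and so does not depend on $a$.

Put $m=i_0$ in general, and $m=i_0-4L_0$ if $\sigma=0$. It follows that for $j>m$ the perturbed matrices for $(b,b)$ and $(b+1,b)$ differ by at most $C\theta^j$. By Lemma \ref{stable}(b), their subspaces $E_j$ differ by at most $C\zeta^{j-m}$. Now write $\Phi^{ab}$ as the sum of the logarithmic determinants of the maps $E_{j-1}\to E_j$, together with $\Theta_b(E_n)$. The terms with $j\le\ell$ depend only on $a$ and cancel. The others contribute at most $C\zeta^{\ell-m}$.
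\end{proof}

By the derivative estimates for harmonic functions,
\begin{equation}\label{side}|\partial_s\partial_{s'}\tilde h(0,0,0)|\le C\zeta^{\ell-i_0+4L_0},\end{equation}
and the third derivatives of $h(s,s')$ are at most $C\zeta^{\ell-i_0}$ on a smaller fixed polydisc. Here and below, derivatives are taken in the real directions.

\begin{lemma}\label{signal}
The matrices $X$ and $X'$ can be chosen so that
\[|\partial_\sigma\partial_{s'}\tilde h(0,0,0)|\ge\omega(i_0,j_0)-C\zeta^{\ell-i_0+4L_0}.\]
\end{lemma}
\begin{proof}
Consider any small perturbation of the matrices along $z^{1b}$, where $b\in\{1,g\}$. Let $\Pi^b_j$ be the projection with image $E_j$ and kernel $\ker(\pi_bM_n\cdots M_{j+1})$. Then
\begin{equation}\label{rec}\Pi^b_{j-1}=(M_j|_{E_{j-1}})^{-1}\Pi^b_jM_j.\end{equation}
Call $Q$ \emph{adapted at $j$} if its image is contained in $E_j$ and its kernel contains $E_j$. For $i<j$ and $M=M_j\cdots M_{i+1}$, the \emph{pull-back} $(M|_{E_i})^{-1}QM$ of such an operator is adapted at $i$. The largest possible norm of the pull-back when $\|Q\|=1$ is $\omega(i,j)$. By \eqref{rec}, $\Pi^b_{j-1}-P_{j-1}$ is the pull-back of $\Pi^b_j-P_j$ plus a bounded adapted operator. Since $\Pi^b_n$ is bounded, Lemma \ref{stable}(a) shows that $\|\Pi^b_j\|\le C$ for all $j$.

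Put $\Delta=\Pi^1_{i_0}-\Pi^g_{i_0}$. Differentiating the logarithm of a determinant gives
\[\partial_\sigma\tilde h(0,0,s')=\re\tr\big(\Delta(s')X_{i_0}\big).\]
We can choose $X$ so that $X_{i_0}$ is any prescribed matrix of norm one over $\KK$. So it suffices to bound $\|\partial_{s'}\Delta(0)\|$ from below. For the unperturbed sequence $z^{11}$, take $Q$ adapted at $j_0$, of norm one, whose pull-back to $i_0$ has norm $\omega(i_0,j_0)$. It can be taken real if $\KK=\mathbb{R}$. Choose $X'$ so that $X'_{j_0}=Q$ along $z^{11}$.

The first $J-1$ letters of $U'$ end at $j_0-1$ in both $z^{11}$ and $z^{1g}$. By \eqref{sep}, the occurrences of $U'$ in these two sequences are of three kinds: those ending before $j_0$, which are common to both; the one ending at $j_0$ in $z^{11}$; and those ending after $j_0+4L_0$. For an occurrence of the first kind, ending at $j$, put $Q_j=P_jX'_j(I-P_j)$, using the unperturbed subspaces. The sequences $z^{11}_{\le j}$ and $z^{11}_{\le j_0}$ end in the same $J$ letters, so $\|X_j'-Q_j\|\le C\zeta^J$. For the three kinds respectively, replace the factor $I+s'X'_j$ by
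\[I+t_1Q_j+t_2(X'_j-Q_j),\qquad I+t_1Q,\qquad I+t_3X'_j.\]
Then $\Delta$ is holomorphic in $(t_1,t_2,t_3)$, and $\partial_{s'}\Delta(0)$ is the sum of its three partial derivatives at the origin.

If only $t_1$ is nonzero, then the subspaces $E_j$ and the restrictions $M_j|_{E_{j-1}}$ are unchanged. In \eqref{rec} the effect is to replace $\Pi^b_j$ by $\Pi^b_j+t_1Q_j$, or by $\Pi^1_{j_0}+t_1Q$. The terms $t_1Q_j$ are the same for both values of $b$ and cancel from $\Delta$. So $\partial_{t_1}\Delta$ is exactly the pull-back of $Q$ to $i_0$, which has norm $\omega(i_0,j_0)$.

If only $t_2$ is nonzero, the perturbation remains small for $|t_2|\le c\zeta^{-J}$. The operator $\Delta$ is the pull-back of $\Pi^1_{j_0-1}-\Pi^g_{j_0-1}$, so its norm is at most $C\zeta^{\ell-i_0}$. Cauchy's estimate gives $\|\partial_{t_2}\Delta\|\le C\zeta^{\ell-i_0+J}$.

If only $t_3$ is nonzero, the change in each $\Pi^b_{i_0}$ is the pull-back of a bounded operator adapted at $j_0+4L_0$. Cauchy's estimate gives $\|\partial_{t_3}\Delta\|\le C\zeta^{\ell-i_0+4L_0}$. Since $J\ge4L_0$, the lemma follows.
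\end{proof}

We now finish the proof. By \eqref{small}, the quantity $\zeta^{\ell-i_0+4L_0}$ is exponentially smaller in $N$ than the right-hand side of \eqref{lower}. So \eqref{side} and Lemma \ref{signal} give
\begin{equation}\label{mixed}|\partial_s\partial_{s'}h(0,0)|\ge c\lambda^{\ell-i_0+L_0}e^{-\varepsilon N}.\end{equation}
This derivative is bilinear over $\mathbb{R}$ in $(X,X')$. After reducing $c$, we may therefore take $X=e$ and $X'=e'$ in $\mathcal{E}$.

As $(\xi_{U,e},\xi'_{U',e'})$ ranges over $[-1,1]^2$, the corresponding $s$ and $s'$ are at most $C\theta^J\le C\lambda^J$ in absolute value. The function $h$ remains defined, and by the bound on its third derivatives the mixed derivative changes by at most $C\zeta^{\ell-i_0}\lambda^J$. This is again negligible, so \eqref{mixed} holds throughout the square with a smaller $c$. In terms of the variables $\xi_{U,e}$ and $\xi'_{U',e'}$, the mixed derivative is at least
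\[c\,\alpha_{2J+L_0}\alpha_J\lambda^{\ell-2J+L_0}e^{-\varepsilon N}\ge\theta^{4J}\lambda^\ell=:\kappa\]
in absolute value, for large $N$. By Lemma \ref{tie} and \eqref{Gamma},
\[|h|/\kappa\le Ce^{\varepsilon N}\big(\lambda^\Gamma\theta^{-32K}\big)^{L_0}\le Ce^{\varepsilon N-2L_0}<e^{-\gamma N}.\]
This contradicts Lemma \ref{BC}(b). Hence $Z$ is a periodic orbit, and Theorem \ref{as} is proved.\qed

\section{Proof of Theorem \ref{generic}}\label{proofgeneric}

Let $\cU$ be a nonempty open subset of $\cC_\theta$ or of $\cC^0_\theta$. By Lemma \ref{mather}(c) we may shrink $\cU$, around a point at which the index is least, so that the index has a constant value $p$ on $\cU$. By Theorem \ref{as}, some $\cA\in\cU$ has a $\chi_p$-maximising periodic orbit $O$. For small $\eta>0$ the cocycle $\cA_\eta=e^{-\eta\psi_O}\cA$ also belongs to $\cU$.

By Lemma \ref{mather}(a), the cocycle $e^{-\beta_p(\cA)}{\wedge^p}\cA_\eta$ satisfies the hypotheses of Lemma \ref{lock}. Indeed, its return matrix on $O$ has spectral radius $1$, and the exterior square of that matrix has spectral radius less than $1$. So $O$ is $\chi_p$-maximising throughout a neighbourhood $\cU'\subseteq\cU$ of $\cA_\eta$. Since the index is $p$, it is also $\chi_1$-maximising there.

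Multiplying a cocycle by $e^{-\eta'\psi_O}$ reduces $\chi_1(\cdot,\nu)$ by $\eta'\int\psi_O\,d\nu$, and this integral vanishes only for the measure on $O$. That measure is therefore the unique $\chi_1$-maximising measure for every cocycle in the open set $e^{-\eta'\psi_O}\cU'$. This set meets $\cU$ when $\eta'>0$ is small.\qed

\section{Proof of Theorem \ref{main}}\label{proofmain}

In this section $\Sigma$ is the full shift on $k$ letters. The following lemma converts a small H\"older perturbation of a tuple of matrices into a small perturbation in a higher dimension. The point is that $\theta$ and $\delta$ do not depend on the number of letters on which the perturbation depends.

\begin{lemma}\label{realise}
Let $\sA$ be a $k$-tuple of invertible $d\times d$ matrices, let $\cA_0(x)=A_{x_0}$, and let $\varepsilon>0$. There are $\theta\in(0,1)$ and $\delta>0$ with the following property. If $\cA\in\cC_\theta$ is locally constant and $\|\cA-\cA_0\|_\theta<\delta$, then there is a $k$-tuple $\widehat\sA$ of matrices of some size $D\ge d$, within $\varepsilon$ of $\sA\oplus0$, such that for all large $n$ and all $x\in\Sigma$ the product $\widehat A_{x_1\cdots x_n}$ has rank $d$ and
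\[C^{-1}\|{\wedge^j}\cA^n(x)\|\le\|{\wedge^j}\widehat A_{x_1\cdots x_n}\|\le C\|{\wedge^j}\cA^n(x)\|\qquad(1\le j\le d).\]
\end{lemma}
\begin{proof}
Let $\tau\in(0,1/2)$ be small and put $\theta=\tau/2$. Suppose that $\cA$ depends on the last $m+1$ letters. Let $\mathcal{V}$ be the space of $\KK^d$-valued functions of the last $m$ letters. With respect to the uniform Bernoulli measure, let $\mathbb{E}_r$ be the conditional expectation given the last $r$ letters. For $F\in\mathcal{V}$ put $F_0=\mathbb{E}_0F$ and $F_r=\mathbb{E}_rF-\mathbb{E}_{r-1}F$, and give $\mathcal{V}$ the Hilbert norm
\[\|F\|_*^2=\sum_{r=0}^m\tau^{-2r}\|F_r\|_2^2.\]
The constant functions form a copy of $\KK^d$, and $\mathbb{E}_0$ is the orthogonal projection onto it.

For a left-infinite sequence $x$ and a letter $a$, put $(S_aF)(x)=F(xa)$. The operator $S_a$ fixes constants. For $r\ge1$ it maps the $r$th summand of $\mathcal{V}$ into the $(r-1)$st, with $L^2$ norm at most $\sqrt k$. Hence $\|S_a-\mathbb{E}_0\|_*\le\tau\sqrt k$.

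If $Q$ is a matrix-valued function of the last $m$ letters, then for $r\ge1$
\[\|(QF)_r\|_2\le\|QF-\mathbb{E}_{r-1}Q\cdot\mathbb{E}_{r-1}F\|_2\le\|Q\|_\theta\big(\|F-\mathbb{E}_{r-1}F\|_2+2\theta^{r-1}\|F\|_2\big).\]
Also $\sum_{r\ge1}\tau^{-2r}\|F-\mathbb{E}_{r-1}F\|_2^2\le2\|F\|_*^2$. So multiplication by $Q$ has norm at most $C_\tau\|Q\|_\theta$, where $C_\tau$ does not depend on $m$.

Define $(\cT_aF)(x)=\cA(xa)^*F(xa)$. The two estimates give
\[\|\cT_a-A_a^*\mathbb{E}_0\|_*\le\|A_a\|\tau\sqrt k+C_\tau\delta(1+\tau\sqrt k).\]
This is less than $\varepsilon$ if we choose first $\tau$ and then $\delta$ small enough. Let $\widehat A_a$ be the adjoint of $\cT_a$. Then $\widehat\sA$ is within $\varepsilon$ of $\sA\oplus0$, and for $|u|=n$
\[(\widehat A_u^*F)(x)=\big(\cA(xu_1\cdots u_n)\cdots\cA(xu_1)\big)^*F(xu).\]
If $n>m$, then $F(xu)$ and the leftmost $n-m$ factors depend only on $u$. Let $M$ be the product of these factors. Then $\widehat A_u^*$ is the composition of a surjective evaluation map $\mathcal{V}\to\KK^d$, the matrix $M^*$, and an injective map $\KK^d\to\mathcal{V}$. The first and last of these belong to finite sets. Likewise $\cA^n(x)$, for $x_1\cdots x_n=u$, is $M$ multiplied by one of finitely many invertible matrices. So the nonzero singular values of $\widehat A_u$ and of $\cA^n(x)$ are both comparable to those of $M$.
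\end{proof}

We now prove Theorem \ref{main}. The stable finiteness property is open by definition, so we must show that it occurs in every nonempty open set $\cU$ of $k$-tuples of compact operators. Identify $\cH$ with $\ell^2$, and a matrix with the operator obtained by bordering it with zeros. Tuples of invertible matrices, of arbitrary size, are dense, and they have positive joint spectral radius.

For a tuple $\sB$ of compact operators with $\varrho(\sB)>0$, define its index to be the largest $p$ such that $\varrho({\wedge^p}\sB)=\varrho(\sB)^p$. This is finite, since $\|{\wedge^j}B_i\|^{1/j}\to0$. The index is at most $p$ exactly when $\varrho({\wedge^{p+1}}\sB)<\varrho(\sB)^{p+1}$. The left-hand side is upper semi-continuous. The right-hand side is lower semi-continuous, by \eqref{BWF} and the continuity of the spectral radius on compact operators. So we may shrink $\cU$ until $\varrho$ is positive and the index has a constant value $p$ on $\cU$.

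Choose a tuple $\sA\in\cU$ of invertible matrices, and $\varepsilon>0$ such that $\cU$ contains the closed $\varepsilon$-ball about $\sA$. Let $\theta$ and $\delta$ be given by Lemma \ref{realise}. By Theorem \ref{generic} in $\cC^0_\theta$, there is a locally constant $\cA$ with $\|\cA-\cA_0\|_\theta<\delta$ whose unique $\chi_1$-maximising measure lies on a periodic orbit $O$. Let $w$ be the word which is repeated in $O$. The tuple associated to $\cA$ by Lemma \ref{realise} belongs to $\cU$, so $\ind\cA=p$. By uniqueness, $O$ is $\chi_p$-maximising.

For small $\eta>0$, Lemma \ref{realise} also applies to $e^{-\eta\psi_O}\cA$, and it gives a tuple $\widehat\sA\in\cU$. Put
\[\cB(x)=e^{-\beta_p(\cA)}{\wedge^p}\widehat A_{x_0},\]
acting on ${\wedge^p}\cH$. By Lemmas \ref{mather}(a) and \ref{realise}, $\cB$ satisfies the bound required in Lemma \ref{lock}. Its return operator on $O$ has finite rank and spectral radius $1$, and the exterior square of that operator has spectral radius less than $1$, because $\widehat\sA$ has index $p$. So the spectral hypothesis also holds. Lemma \ref{lock} now shows that every $\sB\in\cU$ close enough to $\widehat\sA$ satisfies
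\[\varrho(\sB)^p=\varrho({\wedge^p}\sB)=\rho({\wedge^p}B_w)^{1/|w|}\le\rho(B_w)^{p/|w|}\le\varrho(\sB)^p.\]
Thus $\widehat\sA$ has the stable finiteness property.\qed

\begin{proof}[Proof of Corollary \ref{matrices}]
Discard the singular values smaller than $\varepsilon/3$ from each matrix of the given tuple. The resulting matrices have rank at most $9/\varepsilon^2$. After a simultaneous unitary (or orthogonal) conjugation they are supported on the first $d=\lceil18k/\varepsilon^2\rceil$ coordinates.

Take a finite $\varepsilon/3$-net in the set of $k$-tuples of $d\times d$ matrices of norm at most $1$. By Theorem \ref{main}, each point of the net is within $\varepsilon/3$ of a tuple of compact operators with the stable finiteness property. By openness, all of these tuples can be taken to be supported on the first $D_0\ge d$ coordinates, for some $D_0$. They then have the stable finiteness property as tuples of $D\times D$ matrices, for every $D\ge D_0$.
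\end{proof}

\section{Discussion of possible extensions}\label{discussion}

The main remaining problem is to keep the dimension fixed. Our argument uses infinitely many independent parameters in two places. In Lemma \ref{convex} each word has a scalar parameter of its own, and in Lemma \ref{signal} the matrices are changed only at the occurrences of two chosen words. In a fixed dimension one would need to obtain property (F), and a lower bound for some derivative of $h$, from finitely many parameters. We do not know how to do either. Proposition \ref{comb} and Lemmas \ref{tie} and \ref{uniform} use the randomness only through (F), and would be available for such an attempt.

The proof is not effective. It gives no bound for $D_0$ in Corollary \ref{matrices}, or for the length of the optimal word. It also uses the operator norm in an essential way, since the perturbation in Lemma \ref{realise} has large rank.

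Finally, sections \ref{bounded} and \ref{dominated} have a consequence for all cocycles. Applying \eqref{deficit} to the shortest closed path of $G_m$ shows that, for every $\cA\in\cC_\theta$, the periodic orbits of period at most $n$ approximate $\beta_1(\cA)$ to within $O(n^{-r})$ for every $r$. Thus, for cocycles which depend on one side of the sequence, the estimate of \cite{M10} and \cite{BGa} needs no bunching hypothesis. We have not treated cocycles which depend on both the past and the future.

\end{document}
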